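\documentclass[11pt,letterpaper]{amsart}

\usepackage{mathtools, thm-restate}
\usepackage{amsmath,amsthm,amssymb}
\usepackage{enumitem}
\usepackage[colorlinks=true]{hyperref}

\newtheorem{thm}{Theorem}
\numberwithin{thm}{section}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{conj}[thm]{Conjecture}

\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rmk}[thm]{Remark}

\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\Prob}{\mathbb{P}}
\newcommand{\modg}{\mathrm{Mod}_g}
\newcommand{\Ig}{\mathcal{I}_g}
\newcommand{\Kg}{\mathcal{K}_g}
\newcommand{\HFh}{\widehat{HF}}
\newcommand{\Fh}{\widehat{F}}
\newcommand{\spc}{\mathfrak{s}}
\newcommand{\spt}{\mathfrak{t}}
\newcommand{\hcob}{\Theta^3_{\Z}}
\DeclareMathOperator{\dft}{def}
\DeclareMathOperator{\inte}{int}

\begin{document}
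\title{Floer homology and random walks on the Torelli group}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove that, in every genus at least two, homology spheres produced by independent random walks on the Torelli group are linearly independent in the homology cobordism group with probability tending to one. We also find a product of separating twists which strictly raises the Heegaard Floer correction term for every embedding of the surface in every homology sphere, and we use it to determine the size of the fluctuations of the correction term along a random walk. Finally, we show that the Dehn surgery number of a random $3$-manifold tends to infinity in probability.
\end{abstract}
\maketitle

\section{Introduction}\label{sec:intro}
Let $\Sigma_g$ be a closed oriented surface of genus $g\geq 2$, with mapping class group $\modg$. If $S$ is a parameterized copy of $\Sigma_g$ in a closed oriented $3$-manifold $Y$ and $\phi\in\modg$, we write $Y_{S,\phi}$, or just $Y_\phi$, for the result of regluing $Y$ along $S$ by $\phi$. When $S$ is a Heegaard surface of $S^3$, this produces all $3$-manifolds of Heegaard genus at most $g$. The integral homology spheres among them are the manifolds that come from the \emph{Torelli group} $\Ig$, the kernel of the action of $\modg$ on $H_1(\Sigma_g)$. Dunfield and Thurston \cite{DT} proposed to study the typical $3$-manifold by taking $\phi$ to be the position of a random walk. This paper asks what the typical homology sphere looks like from the point of view of four dimensions.

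We begin with what is known. Birman and Craggs \cite{BC} showed that the Rokhlin invariant gives homomorphisms $\Ig\to\Z/2$, and Morita \cite{Mor} computed the failure of the Casson invariant to be a homomorphism. Because of these formulas, the Casson invariant is well understood both as a function of word length \cite{BFP} and along random walks \cite{LMW}. However, it is not an invariant of homology cobordism, and the Rokhlin invariant is silent on half of the Torelli group. The homology cobordism group $\hcob$ has infinite rank by work of Furuta \cite{Fur} and Fintushel--Stern \cite{FS}, and many linearly independent families are now known \cite{DHST,NST}. These families are built from special manifolds, such as Seifert spaces and surgeries on knots, whose Floer-theoretic invariants are accessible. A random Heegaard splitting, in contrast, is a complicated hyperbolic manifold \cite{Mah}, and there is no analogue of Morita's formula for these invariants. To our knowledge, it was not known that the probability of bounding a homology ball tends to zero.

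Our main result is that random homology spheres satisfy no relations at all. Let $\Kg\subset\Ig$ be the \emph{Johnson kernel}, the subgroup generated by separating twists. Call a probability measure $\mu$ on $\modg$ \emph{admissible} if the semigroup generated by its support contains $\Kg$. Examples are the uniform measure on a finite symmetric generating set of $\modg$, the same for $\Ig$ when $g\geq3$, and any measure whose support is $\Ig$ or $\Kg$. No symmetry or moment condition is imposed. We write $w_n$ for a product of $n$ independent $\mu$-distributed elements.

\begin{restatable}{thm}{independence}\label{thm:independence}
Let $g\geq 2$ and let $\mu$ be an admissible measure supported in $\Ig$. There is a constant $C$ with the following property. For every homology sphere $Y$ with a genus $g$ Heegaard surface $S$, every subgroup $\Gamma\subset\hcob$ of finite rank $\rho=\dim(\Gamma\otimes\Q)$, and every $n\geq1$,
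\[
\Prob\big([Y_{S,w_n}]\in\Gamma\big)\leq \frac{C(\rho+1)}{\sqrt n}.
\]
\end{restatable}

\begin{cor}\label{cor:independent}
In the setting of Theorem~\ref{thm:independence}, the following hold.
\begin{enumerate}
\item With probability at least $1-Ck^2/\sqrt n$, $k$ independent samples of $Y_{w_n}$ generate a subgroup $\Z^k$ of $\hcob$.
\item Almost surely, the homology spheres $Y_{w_1},Y_{w_2},\dots$ along a single sample path generate a subgroup of $\hcob$ of infinite rank.
\end{enumerate}
\end{cor}
\begin{proof}
The classes having a nonzero multiple in the span of $j$ given classes form a subgroup of rank at most $j$. For (1), condition on the first $j$ samples, apply the theorem to the next one, and sum over $0\leq j<k$. For (2), condition on the first $2^j$ steps. The next $2^j$ steps form a new random walk along a Heegaard surface of $Y_{w_{2^j}}$. So the probability that $Y_{w_{2^{j+1}}}$ is rationally dependent on $Y_{w_1},Y_{w_2},Y_{w_4},\dots,Y_{w_{2^j}}$ is at most $C(j+2)2^{-j/2}$. By the Borel--Cantelli lemma, this almost surely happens for only finitely many $j$.
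\end{proof}

Our second result concerns the Heegaard Floer correction term $d$ of \cite{OSabs}. Afton, Kuzbary and Lidman \cite[Theorem 1.1]{AKL} proved that $|d(Y_{S,\phi})-d(Y)|$ is bounded by a linear function of the word length of $\phi\in\Ig$, uniformly in the homology sphere $Y$ and the surface $S$. They also found many infinite subsets of $\Ig$ on which $d$ is bounded, including the powers of any separating twist, and conjectured that it is bounded on every abelian subgroup \cite[Conjecture 1.10]{AKL}. A cyclic counterexample for a genus two Heegaard surface of $S^3$ was recently found in \cite{CT}, along with an example in the Johnson kernel in genus four. Those results are about particular surfaces. We prove a lower bound which, like the upper bound of \cite{AKL}, does not depend on the embedding.

\begin{restatable}{thm}{raising}\label{thm:raising}
For every $g\geq2$ there is a product $\phi\in\Kg$ of positive separating twists such that
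\[
d(Y_{S,\phi})\geq d(Y)+2
\]
for every homology sphere $Y$ and every embedded surface $S\subset Y$ of genus $g$.
\end{restatable}

\begin{cor}
For every homology sphere $Y$ and every surface $S\subset Y$ of genus $g\geq2$, we have $|d(Y_{S,\phi^n})-d(Y)|\geq 2|n|$ for all $n\in\Z$. In particular, the conjecture of \cite{AKL} fails for every such pair $(Y,S)$.
\end{cor}
\begin{proof}
The manifold $Y_{\phi^{n+1}}$ is obtained from $Y_{\phi^n}$ by regluing along a parallel copy of $S$ by $\phi$.
\end{proof}

Because Theorem~\ref{thm:raising} holds for all embeddings, it can be applied to a copy of $\phi$ in the middle of a long word about which nothing else is known. This leads to the following.

\begin{restatable}{thm}{randomd}\label{thm:randomd}
Let $g\geq2$ and let $\mu$ be an admissible measure supported in $\Ig$. There is a constant $C$ such that, for every genus $g$ surface $S$ in a homology sphere $Y$, every $k\in\Z$ and every $n\geq 1$,
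\[
\Prob\big(d(Y_{S,w_n})=k\big)\leq \frac{C}{\sqrt n}.
\]
If $\mu$ has finite support, then the largest of these probabilities has order exactly $1/\sqrt n$, and the variance of $d(Y_{S,w_n})$ has order exactly $n$, as $n\to\infty$.
\end{restatable}

Thus, with probability tending to one, a random homology sphere does not embed smoothly in $S^4$, and no connected sum of copies of it bounds even a rational homology ball.

Finally, we leave the setting of homology spheres. The \emph{Dehn surgery number} $S_D(Y)$ is the least number of components of a link in $S^3$ having a rational surgery to $Y$. Daemi, Liu and Miller Eismeier \cite{DLM} recently gave the first examples with cyclic first homology and $S_D>2$. Building on their work, we show that large surgery number is the rule in every fixed Heegaard genus $g\geq 2$. The statement includes the original model of Dunfield and Thurston.

\begin{restatable}{thm}{surgerynumber}\label{thm:surgery}
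Let $g\geq2$ and let $\mu$ be an admissible measure on $\modg$. There is a constant $C$ such that, for every genus $g$ surface $S$ in a closed oriented $3$-manifold $Y$ and all integers $s\geq0$ and $n\geq1$,
\[
\Prob\big(S_D(Y_{S,w_n})\leq s\big)\leq\frac{C(s+1)}{\sqrt n}.
\]
\end{restatable}

We never compute an invariant of a random manifold. Instead, we find a fixed mapping class whose insertion into any word moves the resulting manifold strictly in one direction. A random word has linearly many places where this mapping class could equally well be present or absent, and the probability estimates then follow from Erd\H{o}s's solution of the Littlewood--Offord problem \cite{Erd}. For Theorem~\ref{thm:independence}, the direction is measured by combining the mod $2$ instanton invariant $q_3$ of Fr{\o}yshov \cite{Fro,DLM} with the Chern--Simons filtration of Nozaki, Sato and Taniguchi \cite{NST}.

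The rate $1/\sqrt n$ is optimal for the correction term, but we do not expect it to be optimal for homology cobordism.

\begin{conj}
For a finitely supported admissible measure on $\Ig$ and a Heegaard surface $S\subset S^3$, the probability that $S^3_{S,w_n}$ bounds a homology ball decays exponentially in $n$.
\end{conj}

\subsection{Outline} Section~\ref{sec:background} fixes conventions and states the results we quote. Theorem~\ref{thm:raising} is proved in Section~\ref{sec:raising}. Section~\ref{sec:rank}, which is independent of Section~\ref{sec:raising}, contains the deterministic statements about homology cobordism and surgery number. Theorems~\ref{thm:independence}, \ref{thm:randomd} and~\ref{thm:surgery} are deduced in Section~\ref{sec:random}.

\section{Background}\label{sec:background}
All manifolds are smooth and oriented, closed $3$-manifolds are connected, and all Floer groups have coefficients in $\F=\Z/2$. A cobordism $W$ from $Y$ to $Y'$ has $\partial W=-Y\sqcup Y'$.

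\subsection{The Torelli group}\label{ss:torelli}
We write $T_c$ for the positive Dehn twist along $c$. We have $\mathcal I_2=\mathcal K_2$ by \cite{Pow}. For $g\geq3$, the group $\Kg$ is the kernel of the Johnson homomorphism $\Ig\to\Lambda^3H_1(\Sigma_g)/H_1(\Sigma_g)$, which is $\modg$-equivariant \cite{Joh}. A hyperelliptic involution $\iota$ acts on the target by $-1$. Hence, for all $g\geq 2$,
\begin{equation}\label{eq:johnson}
\phi\cdot\iota\phi\iota^{-1}\in\Kg\qquad\text{whenever }\phi\in\Ig.
\end{equation}

We will use the following curves. View $\Sigma_g$ as a regular $4g$-gon with opposite sides identified by translations. The vertices become one point $p$, and we call the center $q$. The sides give simple loops $a_1,\dots,a_{2g}$ through $p$. The segment joining the midpoints of the two copies of $a_i$ gives a simple loop $b_i$ through $q$. Any two of the $b_i$ cross exactly once, at $q$. Any two of the $a_i$ cross exactly once, at $p$, since a small circle about $p$ meets them in the order $a_1,\dots,a_{2g},a_1,\dots,a_{2g}$. So for $i\neq j$, regular neighborhoods of $a_i\cup a_j$ and of $b_i\cup b_j$ are once-punctured tori. The $a_i$ generate $\pi_1(\Sigma_g)$, and the boundary of the neighborhood of $a_i\cup a_j$ is a separating curve freely homotopic to the commutator of $a_i$ and $a_j$.

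\subsection{Dehn twists and cobordisms}\label{ss:cobordisms}
Our sign conventions are those of \cite[Section 2]{AKL}. Regluing by $T_c^n$ is the same as $-1/n$-surgery on $c$, measured against the surface framing. Regluing by a product is the same as regluing by its factors along successive parallel copies of $S$. In particular, if $\phi$ is a product of positive separating twists, then $Y_\phi$ is obtained from $Y$ by $-1$-surgery on each component of a boundary link, and the trace of this surgery has a summand $\langle-1\rangle$ in its intersection form for each twist.

For $u,v,\phi\in\modg$, we say that $u\phi v$ is obtained from $uv$ by \emph{inserting} $\phi$. In this case $Y_{u\phi v}$ is obtained from $Y_{uv}$ by regluing by $\phi$ along a suitably parameterized parallel copy of $S$. This copy is a Heegaard surface if $S$ is.

\begin{dfn}
A \emph{$\phi$-chain of length $k$} is a sequence $u_0,\dots,u_k$ in $\modg$ in which each term is obtained from the previous one by one or more insertions of $\phi$.
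\end{dfn}

A \emph{$2$-handle cobordism} is the trace $W$ of an integral surgery on a link. Let $b^\pm(W)$ be the largest dimension of a positive, respectively negative, definite subspace of $H_2(W;\mathbb R)$. We define the \emph{defect} of $W$ by
\[
\dft(W)=\#\{\text{$2$-handles}\}-b^-(W).
\]
Then $b^+(W)\leq\dft(W)$, and the defect is subadditive under composition. It is unchanged if we take the connected sum of both ends with a fixed $3$-manifold, away from the link.

\begin{lem}\label{lem:rational}
If $Y'$ is obtained from $Y$ by Dehn surgery on an $s$-component link, then there is a $2$-handle cobordism from $Y$ to $Y'$ of defect at most $s$.
\end{lem}
\begin{proof}
Expand each finite coefficient as a continued fraction $n_1-1/(n_2-1/(\cdots))$ with $n_i\leq-2$ for $i\geq2$. Reverse slam dunks replace the surgery by an integral one, in which each component acquires a chain of unknots with framings $n_2,n_3,\dots$. These unknots span a negative definite lattice.
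\end{proof}

\subsection{3-manifold invariants}\label{ss:invariants}
We first list what we need from Heegaard Floer theory. For a closed connected oriented surface $R\subset Y$, set
\[
\HFh(Y|R)=\bigoplus_{\langle c_1(\spt),[R]\rangle=2g(R)-2}\HFh(Y,\spt).
\]
A $2$-handle cobordism $W$ with a $\mathrm{Spin}^c$ structure $\spc$ induces maps $\Fh_{W,\spc}$ and $F^-_{W,\spc}$, where we always use a basepoint away from the link and the vertical path over it.
\begin{enumerate}[label=(H\arabic*)]
\item\label{H:comp} The composite of two such maps is the sum of the maps of the composite cobordism, over the $\mathrm{Spin}^c$ structures with the given restrictions \cite{OSfour,Zem}.
\item\label{H:tri} The groups $\HFh$ of three surgeries on a knot, along slopes of pairwise distance one, form an exact triangle. Its maps are those of the $2$-handle cobordisms, summed over all $\mathrm{Spin}^c$ structures \cite{OSprop,OSdouble}.
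\item\label{H:kun} There is an isomorphism $\HFh(Y\#Z)\cong\HFh(Y)\otimes\HFh(Z)$ respecting $\mathrm{Spin}^c$ structures, under which handles attached to $Y$ act on the first factor \cite{OSprop,OSabs}.
\item\label{H:fib} If $Z$ fibers over the circle with fiber $R$ of genus at least two, then $\HFh(Z|R)\neq0$. Indeed, the corresponding summand of $HF^+$ is nonzero \cite[Section 5]{OSsymp}.
\item\label{H:adj} (Adjunction relation, \cite[Theorem 3.1]{OSsymp}.) Let $\Sigma\subset W$ be a closed connected embedded surface with $\langle c_1(\spc),[\Sigma]\rangle-[\Sigma]^2=-2g(\Sigma)$. Then there are a $\mathrm{Spin}^c$ structure $\spc'$ and an element $\xi\in\F[U]\otimes\Lambda^*H_1(\Sigma)$ of degree $2g(\Sigma)$ such that $\Fh_{W,\spc}(\cdot)=\Fh_{W,\spc'}(i_*\xi\otimes\cdot)$. Here $U$ has degree two and $i_*$ is induced by $H_1(\Sigma)\to H_1(W)/\mathrm{Tors}$.
\end{enumerate}
Since $U$ acts by zero on $\HFh$, only the term of $\xi$ in the top exterior power of $H_1(\Sigma)$ contributes in \ref{H:adj}. Consequently, in that situation,
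\begin{equation}\label{eq:adj}
\Fh_{W,\spc}=0\qquad\text{if $H_1(\Sigma;\Q)\to H_1(W;\Q)$ is not injective.}
\end{equation}

Up to a fixed shift, the correction term $d(Y)\in2\Z$ of a homology sphere is the top degree of a homogeneous element of $HF^-(Y)$ which is not $U$-torsion. The next observation is standard.

\begin{lem}\label{lem:dgoesup}
Let $W$ be the trace of $-1$-surgery on a link with vanishing linking numbers in a homology sphere $Y$, with outgoing end $Y'$. Suppose that $c_1(\spc)$ is $\pm1$ on the class of each handle and that $\Fh_{W,\spc}=0$. Then $d(Y')\geq d(Y)+2$.
\end{lem}
\begin{proof}
The map $F^-_{W,\spc}$ has degree zero, and it becomes an isomorphism after inverting $U$ \cite[Section 9]{OSabs}. Let $x\in HF^-(Y)$ be a homogeneous non-torsion element of top degree. Then $y=F^-_{W,\spc}(x)$ is non-torsion, and its image in $\HFh(Y')$ is zero. Exactness of $HF^-\xrightarrow{U}HF^-\to\HFh$ gives $y=Uy'$, where $y'$ is non-torsion and $\deg y'=\deg x+2$.
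\end{proof}

We now turn to instanton theory. Let $P$ be the Poincar\'e sphere, and write $mP$ for the connected sum of $m$ copies of it. Fr{\o}yshov's invariant $q_3$ \cite{Fro} assigns an integer to each homology sphere.

\begin{thm}[{\cite[Theorem 2]{DLM}}]\label{thm:q3}
For the appropriate orientation of $P$, we have $q_3(mP)=m$ for all $m\geq0$. If $W$ is a cobordism from $Y$ to $Y'$ between homology spheres and $H_1(W;\Z)$ has no $2$-torsion, then
\[
-b^+(W)\leq q_3(Y')-q_3(Y)\leq b^-(W).
\]
\end{thm}

We fix this orientation of $P$. Note that $q_3$ is a homology cobordism invariant, and that the hypothesis on $H_1$ holds for every $2$-handle cobordism between homology spheres.

Counting flow lines to the trivial connection defines a class $[\theta]$ in instanton cohomology. Nozaki, Sato and Taniguchi define $r_s(Y)\in(0,\infty]$, for $s\in[-\infty,0]$, as the supremum of those $r$ for which $[\theta]$ vanishes in the Chern--Simons window $[s,r]$. We use $r_0$ with coefficients in $\F$, which is denoted $r_0^{\F}$ in \cite{NST}.

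\begin{thm}[{\cite[Theorem 1.1 and Section 3]{NST}}]\label{thm:r0}
The number $r_0$ is a homology cobordism invariant, $r_0(S^3)=\infty$, and the following hold.
\begin{enumerate}
\item If $W$ is a negative definite cobordism from $Y$ to $Y'$ with $H_1(W;\Z)=0$, then $r_0(Y)\leq r_0(Y')$. If in addition $W$ is simply connected and $r_0(Y)<\infty$, then $r_0(Y)<r_0(Y')$.
\item $r_0(Y\#Y')\geq\min\{r_0(Y),r_0(Y')\}$.
\end{enumerate}
\end{thm}

\begin{rmk}
In \cite{NST}, part (1) is proved over any coefficient ring, while part (2) is recorded over $\Q$. The proof of (2) is the same over any field. It counts the ends of one-dimensional moduli spaces on the $1$-handle cobordism between $Y\sqcup Y'$ and $Y\#Y'$, where the trivial connection is the only reducible and is counted once, so no division occurs. The mod $2$ version is the one used, with the extra data of an involution, in \cite{ADMT}.
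\end{rmk}

The two invariants are linked through their definitions. By the definition of $q_3$ (see \cite{Fro} and \cite[Section 2.1]{DLM}), the inequality $q_3(Y)>0$ requires the functional $I(Y;\F)\to\F$ counting flow lines to the trivial connection to be nonzero. This functional is the unfiltered class $[\theta]$ of $Y$ or of $-Y$, depending on orientation conventions. There are finitely many generators in each degree, so a nonzero $[\theta]$ is already nonzero in a window $[-\infty,r]$ with $r$ finite. Since $r_0\leq r_{-\infty}$, we obtain
\begin{equation}\label{eq:finite}
q_3(Y)>0\quad\Longrightarrow\quad\min\{r_0(Y),r_0(-Y)\}<\infty.
\end{equation}
This is the mod $2$ counterpart of one direction of \cite[Corollary 1.3]{NST}.

\section{A mapping class which raises the correction term}\label{sec:raising}
By Lemma~\ref{lem:dgoesup}, it is enough to find a product of positive separating twists whose cobordism map on $\HFh$ vanishes for every embedding. We will use exact triangles to build $\HFh(Y)$ from finitely many groups, each of which is killed by a single twist. All of the triangles are supported near the surface, so their number does not depend on $Y$.

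This strategy was suggested by Seidel's relation between Dehn twists and generation of Fukaya categories \cite{Sei} and by Auroux's generators for symmetric products \cite{Aur}, although we use neither result. To carry it out with closed manifolds, we borrow the closures of sutured manifolds of Kronheimer and Mrowka \cite{KM}.

\subsection{Twelve twists}
Consider the octagon model of $\Sigma_2$ from Section~\ref{ss:torelli}. The eight segments from the center to the vertices, which we call \emph{radii}, cut $\Sigma_2$ into four quadrilaterals $Q_1,\dots,Q_4$. The corners of $Q_i$ are $p,q,p,q$ in this order, and its diagonals are $a_i$ and $b_i$. Let $G$ be $\Sigma_2$ with a small open disk in the interior of $Q_4$ removed.

The surface $G$ contains six once-punctured tori, namely thin neighborhoods of $a_i\cup a_j$ and of $b_i\cup b_j$ for $1\leq i<j\leq3$. List each of them twice, as $G_1,\dots,G_{12}$, and choose signs $\epsilon_1,\dots,\epsilon_{12}\in\{\pm1\}$ so that each torus occurs once with each sign. Fix an embedding $G\subset\Sigma_g$ and put
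\[
\psi=T_{\partial G_1}T_{\partial G_2}\cdots T_{\partial G_{12}}\in\Kg.
\]
The mapping class in Theorem~\ref{thm:raising} will be a power of $\psi$.

A \emph{placement} is an orientation-preserving embedding of $G\times[-1,1]$ in a closed $3$-manifold $Y$. Regluing by $\psi$ is $-1$-surgery on the link $L$ with components $\partial G_m\times\{t_m\}$, for suitably ordered distinct levels $t_m\in(\frac12,1)$. The resulting manifold $Y_\psi$ still contains $G\times[-1,\frac12]$. After rescaling $[0,\frac12]$ to $[0,1]$ this is again a placement, so we can iterate.

Let $N=G\times[-1,0]$, a handlebody of genus four. A \emph{model} is a pair $(X,R)$, where $X$ is a compact connected $3$-manifold with $\partial X=\partial N$ and $R\subset\inte X$ is a closed connected oriented surface. Given a placement, let
\[
Y[X]=(Y\setminus\inte N)\cup X,
\]
with a basepoint in $X$. Let $W$ be the trace of $-1$-surgery on $L\subset Y[X]$, a cobordism to $Y_\psi[X]$. Capping off $G_m\times\{t_m\}$ with the core of its handle gives a torus $\widehat G_m\subset W$ of square $-1$. Each $\mathrm{Spin}^c$ structure on $Y[X]$ has a unique extension $\spc$ to $W$ satisfying
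\begin{equation}\label{eq:signs}
\langle c_1(\spc),[\widehat G_m]\rangle=\epsilon_m\qquad(1\leq m\leq12).
\end{equation}
The maps $\Fh_{W,\spc}$ for these extensions together define
\[
\Psi\colon\HFh(Y[X]|R)\to\HFh(Y_\psi[X]|R).
\]

\begin{dfn}
A model $(X,R)$ is \emph{nilpotent} if there is an $\ell\geq1$ such that $\Psi^\ell\colon\HFh(Y[X]|R)\to\HFh(Y_{\psi^\ell}[X]|R)$ is zero for every placement in every $Y$.
\end{dfn}

This does not depend on the basepoint, which can be moved by an isotopy supported in $X$.

\begin{lem}\label{lem:triad}
Let $X_0,X_1,X_2$ be obtained from a model $(X,R)$ by surgeries on a knot in $X\setminus R$, along slopes of pairwise distance one. If two of the models $(X_i,R)$ are nilpotent, so is the third.
\end{lem}
\begin{proof}
The maps in \ref{H:tri} preserve the evaluation of $c_1$ on $R$, so the three groups $\HFh(Y[X_i]|R)$ form an exact triangle. Its maps commute with $\Psi$. Indeed, attaching the thirteen handles in either order gives the same cobordism. By \ref{H:comp}, both composites are the sum of its maps over all $\mathrm{Spin}^c$ structures which satisfy \eqref{eq:signs} and evaluate to $2g(R)-2$ on $R$.

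Label the models so that
\[
\HFh(Y[X_0]|R)\to\HFh(Y[X_1]|R)\to\HFh(Y[X_2]|R)
\]
is exact and $X_0,X_2$ are nilpotent, with exponents $\ell_0,\ell_2$. For $x$ in the middle group, $\Psi^{\ell_2}x$ has image zero in the triangle for $Y_{\psi^{\ell_2}}$. It therefore comes from $\HFh(Y_{\psi^{\ell_2}}[X_0]|R)$, and so $\Psi^{\ell_0+\ell_2}x=0$.
\end{proof}

\subsection{Sutured models}
A \emph{sutured model} is a pair $(M,\gamma)$ of the following kind. The manifold $M$ is compact and connected, and $\partial M=\partial N\sqcup\partial_1M$ with $\partial_1M$ connected. The \emph{sutures} $\gamma\subset\partial_1M$ form a nonempty multicurve which divides $\partial_1M$ into subsurfaces $R_+$ and $R_-$, each with boundary $\gamma$, such that $\chi(R_+)=\chi(R_-)$.

Choose a compact connected oriented surface $A$ of genus at least two, with $\partial A$ identified with $\gamma$, and a once-punctured torus $A_0\subset\inte A$. Attach $A\times[-1,1]$ to $M$ by gluing $\partial A\times[-1,1]$ to a neighborhood of $\gamma$. This replaces $\partial_1M$ by two connected surfaces $R_\pm\cup(A\times\{\pm1\})$ of the same genus. Glue them to each other so as to obtain an oriented manifold $X$, using any diffeomorphism which carries $A_0\times\{1\}$ to $A_0\times\{-1\}$ and induces $-1$ on $H_1(A_0)$. Let $R\subset X$ be their common image, oriented as $A$. We call the model $(X,R)$ a \emph{closure} of $(M,\gamma)$. The condition on the gluing ensures that
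\begin{equation}\label{eq:A0}
A_0\subset R\quad\text{and}\quad H_1(A_0;\Q)\to H_1(X;\Q)\text{ is zero.}
\end{equation}

We say that $(M,\gamma)$ is \emph{nilpotent} if all of its closures with $A$ of sufficiently large genus are nilpotent. The exponent may depend on the closure. Surgery in $\inte M$ commutes with forming closures, so Lemma~\ref{lem:triad} holds for sutured models as well.

A \emph{product handle} is a copy of $[0,1]^2\times[-1,1]$, attached along $\{0,1\}\times[0,1]\times[-1,1]$ to the neighborhood $\gamma\times[-1,1]$ of the sutures, compatibly with the last coordinate and with orientations. Attaching one changes $\gamma$ by an oriented band sum. The inverse operation is to cut along a disk whose boundary meets the sutures twice.

\begin{lem}\label{lem:handle}
If $(M',\gamma')$ is obtained from $(M,\gamma)$ by attaching a product handle, then one is nilpotent if and only if the other is.
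\end{lem}
\begin{proof}
A closure of $(M',\gamma')$ formed with a surface $A'$ is a closure of $(M,\gamma)$ formed with the union of $A'$ and a band. Conversely, take a closure of $(M,\gamma)$ with $g(A)\geq3$. Join the two feet of the handle by a nonseparating arc in $A\setminus A_0$. The product of a neighborhood of this arc with $[-1,1]$ is the product handle. So this is also a closure of $(M',\gamma')$, formed with a surface of genus at least $g(A)-1$.
\end{proof}

Suppose that a disk $D\subset\partial_1M$ meets $\gamma$ in three parallel arcs, with endpoints $x_1,\dots,x_6$ in cyclic order. For $k=1,2,3$, let $\gamma_k$ agree with $\gamma$ outside $D$ and consist inside $D$ of three parallel arcs, of which the middle one joins $x_k$ to $x_{k+3}$. These sutures are related by Honda's bypass moves \cite{Hon}. The next proof follows the derivation of the bypass triangle from the surgery triangle by Baldwin and Sivek \cite{BS}.

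\begin{lem}\label{lem:bypass}
Each $(M,\gamma_k)$ is a sutured model. If two of them are nilpotent, so is the third.
\end{lem}
\begin{proof}
Say $\gamma=\gamma_1$. Attach a product handle with one foot on each of the two outer arcs in $D$. The union of the handle and a neighborhood of $D$ in $M$ is a solid torus $V$. Its boundary is the union of a disk and a once-punctured torus $D'$, which has replaced $D$. The outer arcs ran from $x_3$ to $x_2$ and from $x_5$ to $x_6$, up to reversing both. Hence the new sutures meet $D'$ in three disjoint arcs $e_1,e_2,e_3$, where $e_k$ joins $x_k$ to $x_{k+3}$.

Closing up the $e_k$ by diameters of the disk gives three curves on $\partial V$ which pairwise cross once. A parallel copy $\lambda_k$ of the $k$th curve lies in $D'$, misses $e_k$, and meets each of the other two arcs once. The belt circle of the handle misses $e_1$, so $\lambda_1$ is the meridian of $V$.

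Perform the surgery on the core of $V$ after which $\lambda_k$ is the meridian, and cut along the disk that $\lambda_k$ then bounds. This turns the solid torus back into a ball and $D'$ back into a disk. The sutures in this disk consist of $e_k$ and two further arcs, with no closed components, so they are those of $\gamma_k$. Thus the three surgeries give $(M,\gamma_1)$, $(M,\gamma_2)$ and $(M,\gamma_3)$, each with a product handle attached. A product handle lowers both $\chi(R_+)$ and $\chi(R_-)$ by one, which proves the first claim. The second follows from Lemmas~\ref{lem:triad} and~\ref{lem:handle}.
\end{proof}

\subsection{Vanishing of the cobordism map}
Let $N_4\subset N$ be the complement of an open collar of $\partial N$. Write $N_4$ as a ball $N_0$ with four $1$-handles, and let $N_k$ be the union of $N_0$ and the first $k$ of them. Put $M_k=N\setminus\inte N_k$, so that $\partial_1M_k=\partial N_k$. Using the collar $M_4$, we regard $G=G\times\{0\}$ as a subsurface of $\partial N_4$.

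\begin{lem}\label{lem:vanish}
Let $(M_4,\gamma)$ be a sutured model such that $\gamma$ is disjoint from one of the tori $G_m$. Then $\Psi=0$ for every closure and every placement.
\end{lem}
\begin{proof}
The torus $G_m$ lies in $R_+$ or in $R_-$. In either case it is a subsurface of $R$ disjoint from $A_0$. Let $\sigma=\pm1$ compare the orientations of $R$ and $G_m$. Each torus was listed with both signs, so we may choose the index $m$ with $\epsilon_m=-\sigma$.

Push $G_m$ across the collar $M_4$ and then up to level $t_m$. This isotopes $R$ in $Y[X]$ to a surface containing $G_m\times\{t_m\}$. Delete this torus and cap off with the core of the $m$th handle, obtaining a closed surface $R'\subset W$. The other components of $L$ cause no difficulty: we place $R\setminus G_m$ in the interior of the product part of $W$ and extend the core down to meet it. Then $R'$ is embedded, $g(R')=g(R)-1$, and $[R']=[R]-\sigma[\widehat G_m]$. For each $\spc$ contributing to $\Psi$, we have
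\[
[R']^2=-1,\qquad \langle c_1(\spc),[R']\rangle=2g(R)-2-\sigma\epsilon_m=2g(R')+1.
\]
So $\Sigma=-R'$ satisfies the hypothesis of \ref{H:adj}. It contains $A_0$, and therefore $\Fh_{W,\spc}=0$ by \eqref{eq:A0} and \eqref{eq:adj}.
\end{proof}

In the next proof we simplify sutures with respect to a quadrangulation, as in \cite{Mat}.

\begin{prop}\label{prop:M4}
Every sutured model $(M_4,\gamma)$ is nilpotent.
\end{prop}
\begin{proof}
Isotope $\gamma$ so that $p\in R_+$, $q\in R_-$, and $\gamma$ is transverse to the radii. Then $\gamma$ meets each radius an odd number of times. We induct on the total number of intersections.

Suppose that some radius meets $\gamma$ at least three times. A thin neighborhood $D$ of a segment containing three consecutive intersections meets $\gamma$ in three parallel arcs. Each of the other two sets of sutures in Lemma~\ref{lem:bypass} can be drawn to cross this segment only once. They are nilpotent by induction, and hence so is $(M_4,\gamma)$.

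Now suppose that each radius meets $\gamma$ exactly once. For $i\leq3$, the intersection of $\gamma$ with $Q_i$ consists of two disjoint arcs, with one endpoint on each side, and possibly some closed curves. The two arcs cut off a pair of opposite corners. After an isotopy supported in the interior of $Q_i$, the sutures miss the diagonal joining the other two corners. Thus, for each $i\in\{1,2,3\}$, the sutures miss $a_i$ or $b_i$. The same alternative holds for two indices $i<j$, so $\gamma$ misses $a_i\cup a_j$ or $b_i\cup b_j$. After a further isotopy, Lemma~\ref{lem:vanish} applies.
\end{proof}

\begin{prop}\label{prop:Mk}
For $0\leq k\leq4$, every sutured model $(M_k,\gamma)$ is nilpotent.
\end{prop}
\begin{proof}
We use descending induction, starting from Proposition~\ref{prop:M4}. Given $(M_{k-1},\gamma)$, isotope $\gamma$ to cross each foot of the $k$th handle of $N_4$ in a single arc. Delete these two arcs and run two parallel strands along the handle, so that $R_+$ is joined to $R_+$ and $R_-$ to $R_-$. This gives a sutured model $(M_k,\gamma')$ in which the belt circle $\alpha$ of the handle meets $\gamma'$ twice.

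Push $\alpha$ into $\inte M_k$ and consider the slopes $\infty$, $1$ and $0$ with respect to the surface framing. The first two surgeries give $(M_k,\gamma')$ and $(M_k,T_\alpha^{\pm1}\gamma')$, which are nilpotent by induction. After the third, $\alpha$ bounds a disk. Cutting along this disk gives $M_k$ with a $3$-dimensional $2$-handle attached along $\alpha$, which is $M_{k-1}$, and the sutures become $\gamma$. So the third surgery gives $(M_{k-1},\gamma)$ with a product handle attached. Lemmas~\ref{lem:triad} and~\ref{lem:handle} complete the induction.
\end{proof}

\raising*
\begin{proof}
Let $\gamma$ be a single circle on the sphere $\partial N_0$. By Proposition~\ref{prop:Mk}, $(M_0,\gamma)$ has a nilpotent closure $(X,R)$. Let $\ell$ be its exponent and put $\phi=\psi^\ell$. By construction $X=N\#Z$, where $Z$ fibers over the circle with fiber $R$.

A surface $S$ in a homology sphere $Y$ determines a placement, and $Y[X]=Y\#Z$. Let $W$ be the cobordism from $Y$ to $Y_\phi$ given by the $12\ell$ twists, and let $\spc$ be the $\mathrm{Spin}^c$ structure satisfying \eqref{eq:signs} for each of the $\ell$ copies of $L$. By \ref{H:comp} and \ref{H:kun}, the zero map $\Psi^\ell$ is identified with
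\[
\Fh_{W,\spc}\otimes\mathrm{id}\colon\HFh(Y)\otimes\HFh(Z|R)\to\HFh(Y_\phi)\otimes\HFh(Z|R).
\]
Since $\HFh(Z|R)\neq0$ by \ref{H:fib}, we conclude that $\Fh_{W,\spc}=0$. Now apply Lemma~\ref{lem:dgoesup}.
\end{proof}

\section{Families of homology spheres of large rank}\label{sec:rank}
In this section we construct $\omega\in\Kg$ such that every long $\omega$-chain yields many independent classes in $\hcob$. We first show that a gluing map can take the place of many Poincar\'e sphere summands, and then bring in the Chern--Simons filtration.

\subsection{Absorbing Poincar\'e spheres}

\begin{dfn}
A mapping class $\phi\in\modg$ is \emph{absorbing} if there is an $m\geq1$ such that, for every genus $g$ surface $S$ in every closed $3$-manifold $Y$, there is a $2$-handle cobordism from $Y\#mP$ to $Y_{S,\phi}$ of defect at most $m-1$.
\end{dfn}

Suppose that $\phi$ is absorbing with constant $m$, and that $u'$ is obtained from $u$ by $k$ insertions of $\phi$. Using up $m$ copies of $P$ at each insertion, we obtain a $2$-handle cobordism
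\begin{equation}\label{eq:absorb}
W\colon Y_u\#kmP\longrightarrow Y_{u'}\qquad\text{with}\qquad\dft(W)\leq km-k.
\end{equation}

\begin{lem}\label{lem:absorbing}
For every $g\geq2$, the Torelli group $\Ig$ contains an absorbing element.
\end{lem}
\begin{proof}
Let $\alpha_1,\beta_1,\dots,\alpha_g,\beta_g$ be a standard system of curves on $\Sigma_g$ with $\alpha_k\cdot\beta_k=1$, and let $H$ be the handlebody in which the $\alpha_k$ bound disks. Put $t=(T_{\beta_1}\cdots T_{\beta_g})^{\pm1}$, with a sign to be chosen below. Gluing two copies of $H$ by $t$ gives $S^3$. The Poincar\'e sphere has a Heegaard splitting of genus $g$, and any homology sphere with such a splitting is obtained from the genus $g$ splitting of $S^3$ by an element of $\Ig$ (see \cite{Mor}). So there is $f\in\Ig$ such that gluing two copies of $H$ by $tf$ gives the oriented manifold $P$. Let $m=4g+1$ and $u=(tf)^m$. Then $ut^{-m}\in\Ig$, and we claim that this element is absorbing.

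The manifold $Y_u$ is obtained by cutting $Y$ along $S$ and inserting a stack of $m$ mapping cylinders of $tf$, bounded and separated by surfaces $S_0,\dots,S_m$. Let $V$ be the trace of the surface-framed surgery on the curves $\alpha_1,\dots,\alpha_g$ in every one of the $S_i$. Such a surgery at one level amounts to cutting along that level, capping off both sides with $H$, and joining the two caps by a connected sum. Each mapping cylinder is thereby closed up to a copy of $P$. Hence $V$ is a cobordism from $Y_u$ to $Y^\circ\#mP$ with $g(m+1)$ handles, where $Y^\circ$ is the result of surface-framed surgery on $\alpha_1,\dots,\alpha_g\subset S\subset Y$.

We now find a large definite subspace of $H_2(V)$. The form that appears is the usual Maslov form of a sequence of Lagrangians. Identify the stack with $S_0\times[0,1]$. Since $f\in\Ig$, the copy of $\alpha_k$ in $S_i$ has homology class $\alpha_k+i\eta\beta_k$, where the sign $\eta=\pm1$ is reversed when $t$ is inverted. Let $x_i$ be the cycle $\sum_kn_{ik}\alpha_k$ in $S_i$. The cycle $x=x_0+\dots+x_m$ is nullhomologous in the stack provided that
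\begin{equation}\label{eq:null}
\sum_in_{ik}=\sum_ii\,n_{ik}=0\qquad(1\leq k\leq g).
\end{equation}
It then determines a class in $H_2(V)$, whose square is the linking number of $x$ with its framed push-off. We may compute this number after embedding the stack in $S^3$. If $\vartheta$ is the resulting Seifert form, it equals
\[
\sum_{i\leq j}\vartheta(x_i,x_j)+\sum_{i>j}\vartheta(x_j,x_i).
\]
Subtract $0=\vartheta(x,x)=\sum_{i,j}\vartheta(x_i,x_j)$, and recall that $\vartheta-\vartheta^T$ is the intersection form of the surface. Up to a universal sign, we get
\[
\sum_{i<j}x_i\cdot x_j=\eta\sum_k\sum_{i<j}(j-i)\,n_{ik}n_{jk}=-\eta\sum_k\sum_{l=0}^{m-1}\Big(\sum_{i\leq l}n_{ik}\Big)^2.
\]
For the last equality, write $j-i$ as the number of $l$ with $i\leq l<j$ and use $\sum_in_{ik}=0$. This form is definite on the solutions of \eqref{eq:null}, which form a space of dimension $g(m-1)$. Choose the sign in $t$ so that the squares are positive.

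Turning $V$ upside down and reversing its orientation gives a $2$-handle cobordism from $Y^\circ\#mP$ to $Y_u$ of defect at most $g(m+1)-g(m-1)=2g$. Precede it by the $g$ handles leading from $Y\#mP$ to $Y^\circ\#mP$. Follow it by a cobordism from $Y_u$ to $Y_{ut^{-m}}$ of defect at most $g$, which exists by Lemma~\ref{lem:rational} because regluing by $t^{-m}$ is Dehn surgery on $g$ curves. The total defect is at most $4g=m-1$.
\end{proof}

\begin{prop}\label{prop:omega}
For every $g\geq2$ there is an absorbing element $\omega\in\Kg$ with the following property. If $S$ is a Heegaard surface of a homology sphere $Y$, then there is a simply connected negative definite $2$-handle cobordism from $Y$ to $Y_{S,\omega}$.
\end{prop}
\begin{proof}
Conjugates of absorbing elements are absorbing, since we may reparameterize $S$. Products of absorbing elements are absorbing, by composing cobordisms. So Lemma~\ref{lem:absorbing} and \eqref{eq:johnson} give an absorbing element of $\Kg$. Write it as a product of separating twists and their inverses.

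Inserting a positive separating twist corresponds to attaching a handle of defect zero, so it preserves the property of being absorbing. Insert such twists to cancel all of the negative twists. Then insert, for all $1\leq i<j\leq2g$, the twist along the boundary of a neighborhood of $a_i\cup a_j$. The result $\omega$ is absorbing and is a product of positive separating twists.

The trace $W$ of the corresponding surgery on a homology sphere $Y$ is negative definite. If $S$ is a Heegaard surface, then the $a_i$ generate $\pi_1(Y)$, and the handles kill their commutators. Thus $\pi_1(W)$ is an abelian quotient of the perfect group $\pi_1(Y)$, and so it is trivial.
\end{proof}

We fix this $\omega$, and its constant $m$, for the rest of the paper.

\begin{prop}\label{prop:surgerychain}
Let $S$ be a genus $g$ surface in a closed $3$-manifold $Y$, and let $u_0,\dots,u_k$ be an $\omega$-chain. Then $S_D(Y_{u_0})+S_D(Y_{u_k})\geq k$.
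\end{prop}
\begin{proof}
Let $k'\geq k$ be the total number of insertions and let $s=S_D(Y_{u_0})+S_D(Y_{u_k})$. Lemma~\ref{lem:rational} and \eqref{eq:absorb} give $2$-handle cobordisms
\[
k'mP\longrightarrow Y_{u_0}\#k'mP\longrightarrow Y_{u_k}\longrightarrow S^3
\]
whose composite $W$ has $b^+(W)\leq\dft(W)\leq k'm-k'+s$. On the other hand, $b^+(W)\geq k'm$ by Theorem~\ref{thm:q3}. Hence $s\geq k'$.
\end{proof}

\subsection{The rank of a chain}
The last paragraph of the next proof is the independence criterion of \cite{NST}, which goes back to \cite{Fur,FS}. It cannot be applied to the members of the chain, because they need not bound definite manifolds. We apply it to their successive differences.

\begin{prop}\label{prop:rank}
Let $S$ be a genus $g$ Heegaard surface of a homology sphere $Y$, and let $u_0,\dots,u_k$ be an $\omega$-chain. Then $Y_{u_0},\dots,Y_{u_k}$ generate a subgroup of $\hcob$ of rank at least $k/2$.
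\end{prop}
\begin{proof}
Write $Y_j=Y_{u_j}$ and $Z_j=Y_j\#-Y_{j-1}$, and put
\[
r_j^+=r_0(Y_j),\qquad r_j^-=r_0(-Y_j),\qquad c_j=r_0(-Z_j).
\]
Proposition~\ref{prop:omega} gives a simply connected negative definite $2$-handle cobordism from $Y_{j-1}$ to $Y_j$. The same oriented $4$-manifold is a cobordism from $-Y_j$ to $-Y_{j-1}$. By Theorem~\ref{thm:r0}(1),
\begin{equation}\label{eq:strict}
r_{j-1}^+\leq r_j^+\quad\text{and}\quad r_j^-\leq r_{j-1}^-,\quad\text{each strict if its left side is finite.}
\end{equation}
In particular, a finite value occurs at most once among the $r_j^+$ and at most once among the $r_j^-$.

Next, we claim that
\begin{equation}\label{eq:Z}
r_0(Z_j)=\infty\qquad\text{and}\qquad c_j<\infty.
\end{equation}
Summing both ends of the cobordism above with $-Y_{j-1}$ gives a negative definite $2$-handle cobordism from $Y_{j-1}\#-Y_{j-1}$ to $Z_j$. The incoming end is homology cobordant to $S^3$, so $r_0(Z_j)=\infty$. Doing the same with the cobordism \eqref{eq:absorb} and applying Theorem~\ref{thm:q3}, we find that $q_3(Z_j)$ is at least the number of insertions leading from $u_{j-1}$ to $u_j$. So $q_3(Z_j)>0$, and \eqref{eq:finite} gives $c_j<\infty$.

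We can now determine $c_j$ exactly. Apply Theorem~\ref{thm:r0}(2) to the three identities
\[
-[Z_j]=[Y_{j-1}]-[Y_j],\qquad [Y_{j-1}]=[Y_j]-[Z_j],\qquad -[Y_j]=-[Y_{j-1}]-[Z_j].
\]
This gives
\[
c_j\geq\min\{r_{j-1}^+,r_j^-\},\qquad r_{j-1}^+\geq\min\{r_j^+,c_j\},\qquad r_j^-\geq\min\{r_{j-1}^-,c_j\}.
\]
If $r_{j-1}^+$ is finite, then $r_j^+>r_{j-1}^+$ by \eqref{eq:strict}, and the second inequality forces $c_j\leq r_{j-1}^+$. This conclusion is trivial if $r^+_{j-1}=\infty$. In the same way, the third inequality gives $c_j\leq r_j^-$. Therefore
\[
c_j=\min\{r_{j-1}^+,r_j^-\}.
\]
Since the $c_j$ are finite, no value occurs more than twice among $c_1,\dots,c_k$. Choose a set $J$ of at least $k/2$ indices on which they are distinct.

Suppose that $\sum_{j\in J}n_j[Z_j]=0$ is a nontrivial relation. Among the indices with $n_j\neq0$, let $i$ be the one with $c_i$ smallest. We may assume that $n_i>0$. Then
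\[
-[Z_i]=(n_i-1)[Z_i]+\sum_{j\in J\setminus\{i\}}n_j[Z_j].
\]
By \eqref{eq:Z} and the choice of $i$, the right side is a sum, possibly empty, of classes with $r_0>c_i$. Theorem~\ref{thm:r0}(2) then gives $r_0(-Z_i)>c_i$, a contradiction. So the classes $[Z_j]$ with $j\in J$ are linearly independent.
\end{proof}

\section{Proofs of probabilistic results}\label{sec:random}
It remains to show that a random walk is unlikely to land in a set without long chains. We use Erd\H{o}s's extension of Sperner's theorem \cite{Erd}: a family of subsets of a $h$-element set which contains no $k+1$ strictly nested members has size at most
\[
k\binom{h}{\lfloor h/2\rfloor}\leq \frac{k\,2^h}{\sqrt{h+1}}.
\]

\begin{lem}\label{lem:LO}
Let $\mu$ be an admissible measure on $\modg$ and let $\phi\in\Kg$. There is a constant $C$ such that, if $k\geq 1$ and $E\subset\modg$ contains no $\phi$-chain of length $k$, then $\Prob(w_n\in E)\leq Ck/\sqrt n$ for all $n\geq1$.
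\end{lem}
\begin{proof}
Write $\phi$ and $\phi^{-1}$ as products of $a\geq1$ and $b\geq1$ elements of the support of $\mu$. Then both $\phi^{a+b}$ and $1=(\phi\phi^{-1})^a$ are products of exactly $l=a(a+b)$ elements of the support. So for some $0<\varepsilon<1$ and some probability measure $\nu$, the law of $w_l$ is
\[
\varepsilon\cdot\tfrac12(\delta_1+\delta_{\phi^{a+b}})+(1-\varepsilon)\nu.
\]
We may therefore sample $w_n$ as follows. Divide the $n$ steps into $B=\lfloor n/l\rfloor$ blocks of length $l$ and a remainder. Independently declare each block \emph{active} with probability $\varepsilon$. Give each active block the value $1$ or $\phi^{a+b}$ according to a fair coin, and draw the value of each other block from $\nu$.

Condition on everything except the coins, and let $h$ be the number of active blocks. Now $w_n$ is a function of the set of active blocks with value $\phi^{a+b}$, which is a uniformly random subset of an $h$-element set. Enlarging this subset inserts copies of $\phi$. So the subsets for which $w_n\in E$ include no $k+1$ strictly nested members, and the conditional probability that $w_n\in E$ is at most $k/\sqrt{h+1}$. Finally, $h$ is binomial with parameters $B$ and $\varepsilon$, so
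\[
\mathbb E\Big[\frac1{\sqrt{h+1}}\Big]^2\leq\mathbb E\Big[\frac1{h+1}\Big]\leq\frac1{\varepsilon(B+1)}\leq\frac{l}{\varepsilon n}.
\]
We may take $C=\sqrt{l/\varepsilon}$.
\end{proof}

The constant in Lemma~\ref{lem:LO} depends only on $\mu$ and $\phi$. This accounts for the uniformity in $Y$ and $S$ in the three theorems below.

\independence*
\begin{proof}
By Proposition~\ref{prop:rank}, the set $\{u\in\Ig\mid[Y_u]\in\Gamma\}$ contains no $\omega$-chain of length $2\rho+1$. Apply Lemma~\ref{lem:LO}.
\end{proof}

\randomd*
\begin{proof}
Let $\phi$ be as in Theorem~\ref{thm:raising}. Inserting $\phi$ strictly raises $d$, so the set $\{u\in\Ig\mid d(Y_u)=k\}$ contains no $\phi$-chain of length one. Lemma~\ref{lem:LO} gives the first claim.

Suppose that $\mu$ has finite support, and let $\sigma_n^2$ be the variance of $d(Y_{w_n})$. Changing one step of the walk amounts to inserting one of finitely many elements of $\Ig$. By \cite[Theorem 1.1]{AKL}, this changes $d$ by a uniformly bounded amount. The Efron--Stein inequality \cite{Ste} therefore gives $\sigma_n^2=O(n)$. By Chebyshev's inequality, $d(Y_{w_n})$ lies within $2\sigma_n$ of its mean with probability at least $3/4$. Hence
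\[
\frac{3}{4(4\sigma_n+1)}\leq\max_k\Prob\big(d(Y_{w_n})=k\big)\leq\frac C{\sqrt n},
\]
which gives both of the remaining lower bounds.
\end{proof}

\surgerynumber*
\begin{proof}
By Proposition~\ref{prop:surgerychain}, the set $\{u\in\modg\mid S_D(Y_u)\leq s\}$ contains no $\omega$-chain of length $2s+1$. Apply Lemma~\ref{lem:LO}.
\end{proof}

\end{document}
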